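\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\tH}{\widetilde H}
\newcommand{\tG}{\widetilde G}
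\newcommand{\tK}{\widetilde K}
\newcommand{\tX}{\widetilde X}
\newcommand{\tF}{\widetilde F}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\newcommand{\Frob}{\mathrm{Frob}}

\begin{document}
\title[Completed cohomology of $\PGL_2$ over CM fields]{Vanishing of completed cohomology for $\PGL_2$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a CM field of degree $2f$ containing an imaginary quadratic field, and let $p\geq 7$ split completely in $F$. If $f\geq 8$ is divisible by $4$, we show that the completed cohomology of $\PGL_2/F$ vanishes above degree $q_0+l_0$, and that completed homology satisfies the codimension bound conjectured by Calegari and Emerton in every degree below $q_0$. For other $f\geq5$ we lose at most three degrees. The results are integral, hold at every tame level, and involve no localization at a maximal ideal. They reduce the vanishing conjecture of Calegari and Emerton for these groups to an upper bound for the dimension of a Hecke algebra.
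\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
This paper has two aims. The main one is to prove part of the Calegari--Emerton conjecture for a family of locally symmetric spaces of unbounded dimension which are not algebraic varieties. The other, which the first requires, is to compare their completed cohomology with the $p$-adic local Langlands correspondence without any hypothesis on residual Galois representations.

Let $G$ be a semisimple group over a number field. Let $l_0$ be the difference between the ranks of $G_\infty$ and of its maximal compact subgroup, and write the dimension of the symmetric space as $2q_0+l_0$. For a tame level $K^p$ and locally symmetric spaces $Y_{K^pK_p}$, put
\[
\tH^i(K^p,\Z/p^r)=\varinjlim_{K_p}H^i(Y_{K^pK_p},\Z/p^r),\qquad
\tH_i(K^p,R)=\varprojlim_{K_p}H_i(Y_{K^pK_p},R),
\]
where $R=\Z_p$ or $\F_p$. Define $\tH^i_c$ and $\tH_i^{\mathrm{BM}}$ in the same way. Completed homology is finitely generated over an Iwasawa algebra, so it has a codimension.

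\begin{conj}[{\cite[Conjecture 1.5]{CE}}]\label{conj}
With coefficients in $\Z_p$:
\begin{enumerate}
\item for $i<q_0$, the codimension of $\tH_i$ is greater than $q_0+l_0-i$;
\item $\tH_{q_0}$ is $p$-torsion free and has codimension $l_0$;
\item $\tH_i=0$ for $i>q_0$.
\end{enumerate}
\end{conj}

For Shimura varieties the vanishing is known, by work of Scholze \cite{Sch}, Hansen--Johansson \cite{HJ}, Rodr\'iguez Camargo \cite{RC} and He \cite{He}. In many cases it already holds, with compact supports, at unipotent level \cite{CGH,CGJ}. Pan \cite{Pan2} has finer results for Hilbert modular varieties. All of these proofs use the $p$-adic geometry of the variety. The introduction of \cite{CGH} singles out the non-algebraic case as inaccessible beyond small dimensions.

From now on we make the following assumptions.
\begin{quote}
$F$ is a CM field containing an imaginary quadratic field $F_0$, its maximal totally real subfield $F^+$ has degree $f\geq5$, and $p\geq 7$ is a prime which splits completely in $F$.
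\end{quote}
We take $G=\PGL_2/F$. The symmetric space is a product of $f$ hyperbolic $3$-spaces, and $q_0=l_0=f$. Put $f'=4\lfloor f/4\rfloor$.

\begin{thm}\label{main}
Let $K^p$ be any tame level.
\begin{enumerate}
\item If $i<f'$, then $\tH_i(K^p,R)$ and $\tH^{\mathrm{BM}}_i(K^p,R)$ have codimension at least $2f$, for $R=\F_p$ and for $R=\Z_p$.
\item If $i>3f-f'$, then $\tH^i(K^p,\Z/p^r)=\tH^i_c(K^p,\Z/p^r)=0$ for all $r$.
\end{enumerate}
In particular, if $4\mid f$, then Conjecture \ref{conj}(1) holds, and Conjecture \ref{conj}(3) holds for $i>q_0+l_0$.
\end{thm}

For example, for $F=\Q(\zeta_{32})$ and $p\equiv1\bmod 32$ the manifolds have dimension $24$, and their completed cohomology vanishes above degree $16$.

We do not prove vanishing for $q_0<i\leq q_0+l_0$. For a torus, vanishing in this range is the Leopoldt conjecture. Our results show that what remains for $\PGL_2$ is a statement of the same kind.

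\begin{cor}\label{leopoldt}
Suppose that $4\mid f$ and that the Hecke algebra of $\tH^*(K^p,\F_p)$ has Krull dimension at most $3f$, which is the expected dimension of the mod $p$ Galois deformation space. Then $\tH_i(K^p,\Z_p)=0$ for all $i>q_0$, and $\tH_{q_0}(K^p,\Z_p)$ is $p$-torsion free.
\end{cor}

Theorem \ref{main} follows from two results about Galois representations. Let $\TT$ be the algebra of endomorphisms of mod $p$ completed cohomology generated by the Hecke operators and by Pa\v sk\=unas's centres \cite{Pa2} for the groups $\PGL_2(F_v)$, $v\mid p$. A prime $\q$ of $\TT$ has a global Galois representation $\rho_\q$, by \cite{Sch}. It also has local Galois representations $\varrho_{\q,v}$, which come from the centres. Let $c$ denote complex conjugation.

\begin{thm}[Theorem \ref{lgc}]\label{intro-lgc}
For every prime $\q$ and every $v\mid p$, the representation $\varrho_{\q,v}$ is a twist of the semisimplified restriction of $\rho_\q$ or of $\rho_\q^c$ to the decomposition group at $v$.
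\end{thm}

\begin{thm}[Theorem \ref{support}]\label{intro-support}
Let $i<f'$ and let $\q$ lie in the support of $\tH_i(K^p,\F_p)$. Then either the image of $\rho_\q$ is not Zariski dense in $\PGL_2$, or $\rho_\q^c$ is a twist of $\rho_\q$.
\end{thm}

\begin{rem}
Calegari and Geraghty \cite[Conjecture B]{CG} predict that cohomology at finite level lies in degrees $[q_0,q_0+l_0]$ after localization at a non-Eisenstein maximal ideal. Gholami \cite{Gh} proved cases of this for $\GL_2$ over CM fields, at ideals with very large Galois image. No statement of that form implies Theorem \ref{main}, since Eisenstein ideals occur at every level and do contribute outside this range. Theorem \ref{intro-support} is a version of the prediction for the non-closed points of $\Spec\TT$, including those which specialize to an Eisenstein ideal.
\end{rem}

\begin{rem}
Theorem \ref{intro-lgc} is a weak form of a conjecture of Gee and Newton \cite[\S5]{GN}. The closest earlier work is that of Ivan\v ci\'c \cite{Iv}, who studies this compatibility by degree shifting after localizing at a suitable maximal ideal. The use of crystalline points to identify the action of the centre goes back at least to Pan \cite{Pan1}. We need the statement at every prime, including the Hecke eigensystem of the trivial representation.
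\end{rem}

\subsection{Strategy}
As in \cite{Sch,CGH}, we view $\GL_2/F$ as the Siegel Levi subgroup of $\mathrm U(2,2)$, whose Shimura varieties have dimension $4f$. Taking $P$-ordinary parts at a set $\Sigma$ of $p$-adic places of $F^+$ moves classes of degree $j=4(f-|\Sigma|)$ for $\GL_2$ to the middle degree of the boundary. This is the degree shifting of \cite{ACC,CN}. The units of $F$ allow us to turn a mod $p$ class of degree $i<j$ for $\PGL_2$ into an integral torsion class of degree $j$ for $\GL_2$. The quantitative form \cite{AHTW} of the vanishing theorem of Caraiani--Scholze \cite{CS} then makes the class congruent to $P$-ordinary cusp forms, after multiplication by a bounded power of an explicit Hecke operator $D_q$.

This proves Theorem \ref{intro-lgc} wherever some $D_q$ is non-zero. To reach the other points we add level at many Taylor--Wiles primes. Any failure of the theorem would be confined to a bounded neighbourhood of the origin in the diamond variables. A complex of length $3f$ cannot have such small support once there are more than $3f$ variables.

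For Theorem \ref{intro-support} we apply Ribet's method \cite{Ri,BC} to the congruence. It gives a Selmer class for $\rho\otimes\rho^c$ which is trivial at $\Sigma$. Over $F^+$ this Selmer group has two summands, of expected ranks $j-f$ and $j-3f$. The congruence persists under twisting by characters. If $j\leq f$, we find twists which kill both summands, in the manner of Mazur and Rubin \cite{MR}, and obtain a contradiction. This count is where $q_0=f$ appears, and $f'$ appears because $4\mid j$. We pass to limits with ultraproducts, as in \cite{Sch2}.

Finally, Pa\v sk\=unas's theory turns the two theorems into a bound for the dimension of completed homology.

\subsubsection{Organization of the paper}
Section \ref{s:local} contains the local representation theory, and Section \ref{s:prelim} the global preliminaries. Section \ref{s:cong} constructs the congruences. Section \ref{s:lgc} proves Theorem \ref{intro-lgc}. Section \ref{s:selmer} concerns Selmer groups, and Section \ref{s:van} proves the remaining results.

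We write $k$ for a finite field of characteristic $p$, enlarged when convenient, and put $\cO=W(k)[\zeta_p]$, $\varpi=\zeta_p-1$, $E=\cO[1/p]$. The absolute Galois group of $L$ is $\Gamma_L$, the cyclotomic character is $\epsilon$, and its reduction is $\omega$. The Artin map sends uniformizers to geometric Frobenius elements $\Frob$. For an invertible $2\times 2$ matrix $g$ we put $t(g)=\tr(g)^2/\det g$. Two semisimple two-dimensional representations over an algebraically closed field are twists of each other exactly when they have the same function $t$. We call such a representation \emph{dense} if its image is Zariski dense in $\PGL_2$. We fix a non-principal ultrafilter on $\mathbb N$, and ``for most $N$'' refers to it.

\section{Representations of \texorpdfstring{$\PGL_2(\Q_p)$}{PGL2(Qp)}}\label{s:local}

\subsection{The centre}
Consider the category of smooth locally admissible representations of $\PGL_2(\Q_p)$ on $\cO$-torsion modules. We use the following results of \cite{Pa2}; see also \cite[\S1]{PT}.

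After extension of scalars, the blocks correspond to the semisimple representations $\bar r\colon\Gamma_{\Q_p}\to\GL_2(k)$ of determinant $\omega$. The centre of a block is the pseudodeformation ring $R$ of $\bar r$ with determinant $\epsilon$. The Pontryagin dual of the block has a projective generator $P$, and $\Hom(P,-)$ identifies it with the category of pseudocompact modules over the finite $R$-algebra $\cE=\End(P)$. Colmez's functor kills exactly the representations on which $\SL_2(\Q_p)$ acts trivially. It identifies the quotient category with modules over the universal Cayley--Hamilton algebra.

For $\sigma\in\Gamma_{\Q_p}$, the value of $\tr^2/\det$ of the universal pseudodeformation is thus an element $t(\sigma)$ of the centre of the whole category. It is defined over $\cO$ by Galois descent.

\begin{prop}\label{centre}\leavevmode
\begin{enumerate}
\item Let $\pi$ be an irreducible unramified principal series representation of $\GL_2(\Q_p)$. Suppose that a twist of $\Sym^n\otimes\pi$ with trivial central character maps non-trivially to a unitary Banach representation with locally admissible reductions. Then $t(\sigma)$ acts on the image by $t(r(\sigma))$, where $r$ is a crystalline representation attached to $(n,\pi)$.
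\item Let $U$ be a smooth admissible $k$-representation of the diagonal torus, with $\mathrm{diag}(x,1)$ acting by $\chi(x)$. Then $t(\sigma)$ acts on the unnormalized induction of $U$ from the upper triangular Borel subgroup by $2+\chi^2\omega^{-1}(\sigma)+\chi^{-2}\omega(\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), the universal unitary completion is either the Banach representation which corresponds to the irreducible $r$ \cite{BB,Pa1}, or a unitary principal series \cite{BE}. The centre acts on these by the corresponding pseudocharacter \cite{Pa2}. The formula in (2) holds for unitary characters in characteristic zero, with $\epsilon$ for $\omega$. It therefore holds for the universal deformation of a character, whose ring is reduced and flat over $\cO$, and so it holds for $U$.
\end{proof}

In the rest of this section we work modulo $\varpi$, keeping the letters $R,\cE,P$. Let $K_1$ be the first congruence subgroup. The coinvariants $P_{K_1}$ are finite over $R$, because $P/\m_RP$ has finite length. Call a geometric point $R\to L$ \emph{smooth-bearing} if $X\otimes_{\cE}P_{K_1}\neq0$ for every simple $\cE\otimes_RL$-module $X$. The closed point has this property. The property is preserved by quadratic twists, since quadratic characters are trivial on $K_1$.

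\begin{lem}\label{two}
There are $a,b\in\m_R$ such that every point of $\Spec R/(a,b)$ is smooth-bearing.
\end{lem}

\begin{proof}
Suppose first that $\bar r$ is irreducible. Then $\cE=R$ is regular of dimension $3$ \cite[\S6]{Pa2}. The irreducible object of the block is $\pi_1$, where $\pi_n=\text{c-Ind}\,\sigma/T^n$ for a Serre weight $\sigma$. The module $\Hom(P,\pi_n^\vee)$ is free of rank one over $k[T]/T^n$, so we obtain a map $R\to k[[T]]$. The extension $\pi_2$ does not split, as $T$ acts non-trivially on its $\sigma$-isotypic vectors. Hence the map is surjective, and its kernel has two generators. The spaces $\pi_n^{K_1}$ have unbounded dimension, so $P_{K_1}\otimes_Rk((T))\neq0$.

Now let $\bar r=\chi_1\oplus\chi_2$. The characters are distinct because $\omega$ is not a square. Their unramified deformations with fixed product define a surjection $R\to k[[T]]$. At the generic point of this curve, the simple $\cE$-modules are those of the Cayley--Hamilton algebra, namely the two characters. Both arise from parabolic inductions of tame characters over $k[[T]]$, whose $K_1$-invariants have positive rank. So the curve consists of smooth-bearing points.

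If $\chi_1/\chi_2\neq\omega^{\pm1}$, then $R$ is regular of dimension $3$ and the curve is cut out by two equations. Otherwise $R=k[[c_0,c_1,d_0,d_1]]/(c_0d_0+c_1d_1)$, with reducible locus $c_0=c_1=0$ \cite[Appendix B]{Pa2}. After changing the generators of $(d_0,d_1)$, and dually those of $(c_0,c_1)$, the curve is $c_0=c_1=d_0=0$. This is the zero set of $c_1$ and $c_0-d_0$.
\end{proof}

\subsection{Supports and dimensions}
Let $M$ be the dual of a smooth admissible $k$-representation of $\PGL_2(\Q_p)^n$. It meets finitely many blocks. Let $R,\cE,P$ now denote the completed tensor products of the objects above over the $n$ factors, summed over these blocks. The same equivalence of categories holds \cite[Appendix B]{GN}. Since $M$ has finite cosocle, $\mathsf m=\Hom(P,M)$ is finite over $R$. Hence so is $\End(M)$.

\begin{lem}\label{dim}
Let $\TT\subset\End(M)$ be a commutative $R$-subalgebra.
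\begin{enumerate}
\item The dimension of $M$ over the Iwasawa algebra is at most $\dim\TT+n$.
\item A prime of $\TT$ whose images in all $n$ centres are smooth-bearing is maximal.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The quotient of $M$ by a system of parameters of $\TT$ has finite length. Irreducible representations of $\PGL_2(\Q_p)$ have dimension at most $1$ \cite{Mo}, so this quotient has dimension at most $n$. Each parameter lowers the dimension by at most one \cite[Appendix A]{GN}.

(2) Let $R\to L$ be the corresponding geometric point. Then $\mathsf m\otimes_RL$ has a simple quotient $\bigotimes X_v$. So $M_{K_1^n}\otimes_RL$ surjects onto $\bigotimes(X_v\otimes_{\cE_v}P_{v,K_1})\neq0$. By admissibility $M_{K_1^n}$ is finite, so the point is closed.
\end{proof}

\section{Preliminaries on locally symmetric spaces}\label{s:prelim}

The letter $C$ will denote positive integers which depend only on $F$. Its value may increase from one occurrence to the next.

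\subsection{Levels and auxiliary characters}\label{ss:aux}
By the Hochschild--Serre spectral sequence we may shrink the tame level in Theorems \ref{main}(1), \ref{intro-lgc} and \ref{intro-support}. So let $K=K^p$ be the image in $\PGL_2$ of the principal congruence subgroup of $\GL_2$ of level $\mathfrak n$. Here $\mathfrak n\in\Z$ is prime to $p$ and divisible by two distinct primes, which makes all levels below neat.

Let $U$ be the group of units congruent to $1$ modulo $\mathfrak n$. By Kummer theory there is a place $w_0\nmid p\mathfrak n$ such that $U$ has non-trivial image in the maximal $p$-quotient of $\cO_{F,w_0}^\times$. Let $C_{w_0}\subset\cO_{F,w_0}^\times$ be the preimage of this image. Fix a character $\kappa\colon C_{w_0}\to\mu_p$ which is non-trivial on $U$.

Let $S_0$ be the set of places above the rational primes which divide $p\,\mathfrak n\,\mathrm N(w_0)\,\mathrm{disc}(F)$. Fix a maximal ideal $\m$ of the Hecke algebra of $\tH^*(K,k)$; there are finitely many. Let $\rb\colon\Gamma_F\to\GL_2(k)$ be its semisimple Galois representation \cite{Sch}.

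Let $\tF$ be the Galois closure of $F/\Q$. Choose a prime $\ell$ which does not divide $p(p-1)$, $[\tF:\Q]$, $\mathrm{disc}(F)$, the class number $h$ of $F^+$, or the order of the image of $\rb$. By Kummer theory there is a prime $\mathfrak l$ of $F^+$, above a rational prime which splits in $\tF(\zeta_\ell)$, with the following property. Modulo $\mathfrak l$ all units of $F^+$ are $\ell$-th powers, and no generator of $\bar v^h$ is, for $\bar v$ below $S_0$. We obtain a character
\[
\psi\colon\Gamma_{F^+}\to\mu_\ell(k)
\]
of conductor $\mathfrak l$, which we identify with its Teichm\"uller lift. Let $S$ consist of $S_0$ and the places above $\mathfrak l$. Then $\psi$ is non-trivial on the decomposition group at every place of $S$. Its $f$ Galois conjugates are independent characters of $\Gamma_{\tF}$, since they ramify at disjoint sets of places.

For $v\mid p$, fix an element $\varphi_v$ of a pro-$\ell$ subgroup of $\Gamma_{F_v}$ with $\psi(\varphi_v)\neq1$. It lies in the kernel of every continuous pseudodeformation of $\rb$ or of $\rb^c$ \cite[Lemma 3.8]{Ch}.

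A \emph{test prime} is a rational prime $q$, not below $S$, which splits completely in $F$, generates $\F_p^\times$, and satisfies $\psi(\Frob_w)\neq1$ for all $w\mid q$. These conditions hold whenever the Frobenius of $q$ lies in a suitable coset of an open subgroup of $\Gamma_{\tF}$. Put
\[
D_q=\prod_{w\mid q}\bigl(T_w^2-(q+1)^2\bigr).
\]
If $T_w=\tr\rho(\Frob_w)$ with $\det\rho=\omega^{-1}$, the factor at $w$ vanishes exactly when $t(\rho(\Frob_w))=(q+1)^2/q$. The next lemma will be applied to the Galois conjugates of $\rho$, to find test primes with $D_q\neq0$.

\begin{lem}\label{test}
Let $\rho_1,\dots,\rho_n\colon\Gamma\to\GL_2(L)$ be representations of a group over a field. Suppose that each image contains an element whose ratio of eigenvalues is not a root of unity. Let $b\in L^\times$. Then every coset of a subgroup of finite index contains an element $g$ with $t(\rho_i(g))\neq b$ for all $i$.
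\end{lem}

\begin{proof}
The Zariski closure of $\rho_i(\Gamma)$ in $\PGL_2$ is a maximal torus, its normalizer, a Borel subgroup, or $\PGL_2$. On each of its components, $t$ is non-constant or identically zero. The closure of the coset in $\PGL_2^n$ is a union of components of the closure of $\Gamma$. On any one of these, each condition defines a non-empty open subset.
\end{proof}

\subsection{Galois representations}\label{ss:gal}
Let $Q$ be a finite set of places outside $S$, with distinct residue characteristics which split completely in $F$ and are congruent to $1$ modulo $p^N$. Let $K_0(Q)\subset K$ have Iwahori level at $Q$. Let $K_1(Q)$ be the kernel of the map $K_0(Q)\to(\Z/p^N)^Q$ given by the ratios of the diagonal entries. For $w\in Q$, let $1+y_w$ be the diamond operator of a generator of the factor at $w$. We allow $Q=\emptyset$.

For $v\mid p$ and $\sigma\in\Gamma_{F_v}$, Section \ref{s:local} gives an operator $t_v(\sigma)$ on $\tH^*(K_1(Q),k)_\m$. By a \emph{finite submodule} we mean a finite subspace stable under the $T_w$, the $y_w$ and the centres. The whole module is the union of these.

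\begin{thm}[Scholze \cite{Sch}, Hevesi {\cite[Theorem 1.6]{Hev}}]\label{det}
Let $V$ be a finite submodule of $\tH^*(K_1(Q),k)_\m$, and let $B\subset\End(V)$ be generated by the operators above. There is an ideal $I\subset B$ with $I^C=0$ and a continuous two-dimensional determinant of $\Gamma_F$ over $B/I$ with the following properties. It is unramified at $w\notin S\cup Q$, and $\Frob_w$ has characteristic polynomial $X^2-T_wX+q_w$. For $w\in Q$, some element of inertia has trace $(1+y_w)+(1+y_w)^{-1}$.
\end{thm}

The references treat $\GL_2$. Pullback from $\PGL_2$ to $\GL_2$ is injective, by Step 1 of \S\ref{ss:proof}.

For each $\sigma\in\Gamma_F$, fix a non-principal ultrafilter on the places of $F$ along which $\Frob_w$ tends to the class of $\sigma$. Let $T(\sigma)$ be the limit of $T_w$ along it. This operator acts on every locally finite Hecke module, at any level, and commutes with Hecke equivariant maps. In Theorem \ref{det} it is the trace of $\sigma$ modulo $I$.

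From now on $\TT$ is the subalgebra of $\End(\tH^*(K,k)_\m)$ generated by the $T_w$ and the centres. By \S\ref{s:local} it is finite over $R$, so it is complete, semilocal and Noetherian. The function $T(\sigma)$ is a continuous pseudocharacter over $\TT_{\mathrm{red}}$. A prime $\q$ thus has a semisimple representation $\rho_\q$ of $\Gamma_F$, with determinant $\omega^{-1}$, over the algebraic closure of its residue field. The centres give semisimple representations $\varrho_{\q,v}$ of $\Gamma_{F_v}$ with determinant $\omega$.

Let $\tH^i_!$ be the image of $\tH^i_c$ in $\tH^i$. The quotient $\tH^i/\tH^i_!$ embeds in the completed cohomology $\tH^i_\partial$ of the Borel--Serre boundary.

\begin{lem}\label{boundary}
At any tame level, the dual of $\tH^*_\partial$ has dimension at most $4f$. On $\tH^*_\partial$ the function $T$ is a sum of two characters, and $t_v(\sigma)=\omega(\sigma)T(\sigma)^2$ for $\sigma\in\Gamma_{F_v}$.
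\end{lem}

\begin{proof}
The module $\tH^*_\partial$ is a finite sum of parabolic inductions of completed cohomology groups of the diagonal torus. This gives the bound $2f+2f$. The ideles act on the cohomology of the torus through a character $\chi$ of $\Gamma_F^{\mathrm{ab}}$, and $T_w$ acts by $q_w\chi(\Frob_w)+\chi(\Frob_w)^{-1}$. So $T=\chi\omega^{-1}+\chi^{-1}$. Now apply Proposition \ref{centre}(2).
\end{proof}

\subsection{The unitary group}
Let $\tG$ be the quasi-split group $\mathrm U(2,2)$ over $F^+$. Let $P=MN$ be its Siegel parabolic, with $M=\mathrm{Res}_{F/F^+}\GL_2$. (The projective generator will not appear again.) The locally symmetric spaces $\tX_{\tK}$ have complex dimension $d=4f$. For a test prime $q$, let $\Delta_q$ be the spherical Hecke operator with Satake transform
\[
\prod_{\bar w\mid q}\ \prod_{1\leq a\neq b\leq4}\bigl(X_{\bar w,a}/X_{\bar w,b}-q\bigr).
\]

\begin{thm}[{A'Campo--Hevesi--Thorne--Whitmore \cite[\S2.2]{AHTW}}]\label{ahtw}
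Let $\tK$ be neat and hyperspecial at the test prime $q$. Let $W$ be a smooth $\cO$-torsion representation of $\tK$, trivial at $q$. Then $\Delta_q^C$ annihilates $H^i(\tX_{\tK},W)$ for $i<d$, and $H^i_c(\tX_{\tK},W)$ for $i>d$.
\end{thm}

The reference has constant coefficients, levels of product form, and the similitude group, in whose Shimura variety $\tX_{\tK}$ is a union of components. Its operator is $\Delta_q$ times a product of integers $q^m-1$ with $m\leq4$. These are units here, since $p\geq7$. The form above follows by Hochschild--Serre and Poincar\'e duality. It is essential for us that $C$ depends on neither $q$ nor $\tK$.

A cohomological cuspidal representation $\pi$ of $\tG$ has a semisimple Galois representation $r_\pi\colon\Gamma_F\to\GL_4(\overline\Q_p)$, with $r_\pi^c\cong r_\pi^\vee\epsilon^{-3}$ and the expected Hodge--Tate weights. It satisfies local-global compatibility above the rational primes which split in $F_0$, and above those at which $F$ and $\pi$ are unramified \cite[Theorem 2.3.3]{ACC}.

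\section{Congruences with cusp forms}\label{s:cong}

\subsection{The statement}
Let $0\leq i<3f$ and put $j=4\lfloor i/4\rfloor+4$. Since $f\geq5$, we have
\[
1\leq j-i\leq f-1,\qquad 4\leq j\leq4f-4.
\]
Let $\Sigma$ be any set of $f-j/4$ places of $F^+$ above $p$. It is non-empty and omits at least one such place. Let $\theta\colon\Gamma_\Q\to\Theta$ be a homomorphism to a finite abelian $p$-group, unramified at $p$ and surjective on $\Gamma_F$. Let $S'$ consist of $S$ and all places above the rational primes which lie below $Q$ or ramify in $\theta$. Let $q$ be a test prime not below $S'$.

\begin{prop}\label{cong}
Let $V\subset\tH^i_!(K_1(Q),k)_\m$ be a finite submodule. There is a finite set $\cS$ of continuous representations $r\colon\Gamma_F\to\GL_4(\overline\Q_p)$, unramified outside $S'$ and with semisimplified reduction $\rb\psi\oplus\rb^c\psi^{-1}\omega^{-2}$, such that the following hold.
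\begin{enumerate}
\item No $r\in\cS$ has a subrepresentation whose semisimplified reduction is one of these two summands.
\item For $v$ above $\Sigma$, the restriction $r|_{\Gamma_{F_v}}$ is an extension of two-dimensional representations $r_v^+$ and $r_v^-$, on which $\varphi_v$ acts by $\psi(\varphi_v)$ and $\psi(\varphi_v)^{-1}$. The sign of the subrepresentation is independent of $r$ and $v$.
\item Let $T_\cS\subset\prod_{\cS}\overline\Z_p$ be the $\cO$-algebra generated by the traces. There is a homomorphism $T_\cS\to\End(D_q^CV\otimes k[\Theta])$ with
\[
\tr r(\Frob_w)\longmapsto T_w\cdot\psi\theta(\Frob_w)+q_w^2T_{w^c}\cdot\psi\theta(\Frob_w)^{-1}
\]
for all $w\notin S'$ which are split over $F^+$. For each $v$ above $\Sigma$ there is a sign such that $t(r_v^\pm(\sigma))\mapsto t_v(\sigma)$ for all $\sigma\in\Gamma_{F_v}$.
\end{enumerate}
\end{prop}

The last assertion makes sense because, with $\zeta=\psi(\varphi_v)^{\pm1}$,
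\begin{equation}\label{project}
\tr r_v^\pm(\sigma)=\frac{\tr r(\varphi_v\sigma)-\zeta^{-1}\tr r(\sigma)}{\zeta-\zeta^{-1}}\in T_\cS .
\end{equation}
The rest of this section proves the proposition.

\subsection{Ordinary parts}
Choose a principal congruence level at the $p$-adic places outside $\Sigma$, so that $V$ comes from $H_c^i(Y_{K^\Sigma},k)_\m$. Here $K^\Sigma$ is the resulting level away from $\Sigma$, and the level at $\Sigma$ is infinite. Cohomology at infinite level always means a direct limit.

Let $C_F\subset\widehat\cO_F^\times$ consist of the $x\equiv1\bmod\mathfrak n$ with $x_{w_0}\in C_{w_0}$ and $\psi(x)=\theta(x)=1$. Then $C_F\cap\cO_F^\times=U$. Let $K_M^\Sigma$ be the group of integral matrices away from $\Sigma$ which are $1$ modulo $\mathfrak n$, map to $K^\Sigma$, and have determinant in $C_F$. It surjects onto $K^\Sigma$, because the condition on the determinant has odd index. View $\kappa$ as a character of $K_M^\Sigma$ through the determinant.

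Let $\tK^\Sigma$ be hyperspecial outside $S'$. At the other places away from $\Sigma$, let it be the product of $K_M^\Sigma$, the integral points of $N$, and a deep principal congruence subgroup. Then $\tK^\Sigma\cap P$ is a semidirect product with Levi factor $K_M^\Sigma$, and $\kappa$ extends to $\tK^\Sigma$.

Write $M_\Sigma=\prod_{v\mid\Sigma}\GL_2(F_v)$. Let $M_0,N_0,P_0,Z_0$ be the integral points at $\Sigma$ of $M,N,P$ and the centre of $M$. Let $\delta$ be the character of $M_0$ on the top exterior power of $N_0$, extended to $M_\Sigma$ as the unitary character $\delta|\delta|$. For a smooth $\cO$-torsion $M_0$-module $W$ put
\[
\mathsf H(W)=H^d(\tX_{\tK^\Sigma P_0},W\otimes\kappa)^{\mathrm{ord}},
\]
the ordinary part for the Siegel $U_p$-operators at $\Sigma$. It is finite if $W$ is. For this, and for independence of level and weight, see \cite[\S2.2]{CN} and \cite[\S6.4]{CGH}.

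\begin{lem}\label{res}
There is a map
\[
\mathrm{res}\colon\mathsf H(W)\to H^j(X^M_{K_M^\Sigma M_0},W\otimes\kappa\delta^{-1}),
\]
functorial in $W$ and equivariant for the unnormalized Satake transform. Its image contains $\Delta_q^C$ times the image of $H^j_c$.
\end{lem}

\begin{proof}
The locally symmetric space $X^P$ of level $(\tK^\Sigma\cap P)P_0$ is open in the Borel--Serre boundary at each level in the tower. So the image of restriction from the boundary to $X^P$ contains the image of $H^d_c(X^P)$. Restriction commutes with the $U_p$-operators.

The space $X^P$ is a torus bundle over $X^M$. Its cohomology, with or without supports, is that of $X^M$ with coefficients in $R\Gamma(N_0\times N_0',W\otimes\kappa)$, where $N_0'$ comes from the $p$-adic places outside $\Sigma$. Degree zero is a direct summand of $R\Gamma(N_0',-)$. The ordinary part of $R\Gamma(N_0,-)$ is the twist by $\delta^{-1}$ in degree $4|\Sigma|=d-j$. Projection to this summand defines $\mathrm{res}$. For these computations and their Hecke equivariance, see \cite[\S6.6]{CGH} and \cite[\S\S2.3, 4.1]{CN}. Finally, the cokernel of restriction from $\tX$ to its boundary embeds in $H^{d+1}_c$, and Theorem \ref{ahtw} applies.
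\end{proof}

Let $a\equiv-1\bmod p-1$, and let $\mathcal C(-)$ denote continuous functions on $M_0/Z_0$. Put
\[
\cH=\mathsf H(\mathcal C(k)\otimes\delta^{-a}),\qquad \cB=H^j(X^M_{K^\Sigma_MZ_0},k),
\]
\[
\mathcal I_a=\bigl(\mathrm{Ord}_P\,H^d(\tX_{\tK^\Sigma},\kappa\otimes E/\cO)\otimes\delta^{-a}\bigr)^{Z_0}.
\]
These are smooth representations of $M_\Sigma$, and $\cB$ and $\mathcal I_a$ are admissible \cite{Em}. There are $M_\Sigma$-equivariant maps
\begin{equation}\label{roof}
\mathcal I_a\longleftarrow\cH\xrightarrow{\ \mathrm{res}\ }\cB .
\end{equation}
By Hochschild--Serre for $N_0Z_0$ and the Bockstein sequence, the kernel of the left-hand map is built from cohomology of $\tX_{\tK^\Sigma}$ in degrees below $d$. So it is killed by $\Delta_q^C$.

The Hecke algebra of $\tG$ and the centre of $M_\Sigma$ act locally finitely on all these modules. We pass, without changing notation, to the summand where the residual Hecke eigenvalues are those of $\rb\psi\oplus\rb^c\psi^{-1}\omega^{-2}$ and the residual central character is $\psi^2$. On this summand the central action is uniquely of the form $(\psi\nu)^2$, with $\nu$ locally of $p$-power order. Twisting by $(\psi\nu)^{-1}\circ\det$ gives an action of $\prod_{v\mid\Sigma}\PGL_2(F_v)$. This construction is functorial. It defines operators $t_v(\sigma)$ on $\cB$, on $\mathcal I_a$, on their subquotients, and on the Tate module $\Pi_a$ of $\mathcal I_a$. Note that $\Pi_a$ is $\cO$-torsion free.

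\subsection{Classical points}\label{ss:classical}
Call an algebraic representation $\bigotimes_{v\mid\Sigma}(\Sym^{n_v}\otimes\det^{-n_v/2})$ of $M_0/Z_0$ \emph{allowed} if $n_v\geq6$ and $|n_v-n_{v^c}|\geq6$ for all $v$.

\begin{lem}\label{density}
The matrix coefficients of the allowed representations span a dense subspace of $\mathcal C(E)$.
\end{lem}

\begin{proof}
Let $\mu$ be a measure on $\PGL_2(\Z_p)$ which kills all but finitely many irreducible algebraic representations. Choose a non-zero measure $\mu'$ on $K_1$ which kills the others. Polynomials are dense, so $\mu\mu'=0$. Since $\cO[[K_1]]$ is a domain, $\mu=0$. Apply this to one factor at a time.
\end{proof}

Let $W$ be the intersection of $\mathcal C(\cO)$ with a finite sum of allowed isotypic components. By the lemma, $\mathcal C(k)$ is the union of the $W/\varpi$. Given $W$, take $a$ very large. Then each constituent of $W_E\otimes\delta^{-a}$ is the space of $N$-coinvariants of an algebraic representation $V_\lambda$ of $\tG$ which is trivial outside $\Sigma$. The module
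\[
\mathsf D=\varprojlim_n\mathsf H(W/\varpi^n\otimes\delta^{-a})
\]
is finite over $\cO$. By independence of level and weight, $\mathsf D[1/p]$ is a sum of summands of the groups $H^d(\tX,V_\lambda\otimes\kappa)^{\mathrm{ord}}$, at Siegel parahoric level at $\Sigma$. The inclusion $W\subset\mathcal C(\cO)$ gives a map $\mathsf D\to\Pi_a$.

\begin{lem}\label{classical}
The space $\mathsf D[1/p]$ is cuspidal. The set $\cS$ of Galois representations $r_\pi$ of the $\pi$ which occur in it satisfies Proposition \ref{cong}(1) and (2). For each $v$ above $\Sigma$ there is a sign, independent of $\pi$, such that $t_v(\sigma)$ acts by $t(r_{\pi,v}^\pm(\sigma))$ on the image in $\Pi_a\otimes\overline\Q_p$ of the $\pi$-part of $\mathsf D\otimes\overline\Q_p$.
\end{lem}

\begin{proof}
At a $p$-adic place of $F^+$, let $x_1>\dots>x_4$ be the entries of the infinitesimal character of $V_\lambda$. For disjoint subsets $I,I'\subset\{1,2,3,4\}$ of the same size $m\in\{1,2\}$, consider
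\[
\sum_{b\in I}x_b-\sum_{b\in I'}x_b .
\]
Outside $\Sigma$ its absolute value is at most $4$. In $\Sigma$ it is greater than $4$, because the weight is allowed and $a$ is large. So no choice of $I,I'$ at the various places makes this number constant.

By \cite{Fr,FS}, non-cuspidal cohomology would be supported on a cuspidal representation of a proper Levi subgroup with the same infinitesimal character, up to sign. Such a Levi subgroup has a factor $\GL_m/F$. The central character of this factor is a Hecke character, and its triviality on a finite index subgroup of the units makes the number above constant. So all the cohomology is cuspidal.

If (1) fails, then $r_\pi=r'\oplus r'^{c,\vee}\epsilon^{-3}$ with $\dim r'=2$, since the two residual summands have no common constituent. Purity of the algebraic Hecke character $\det r'$ gives the same contradiction.

Let $\bar v\in\Sigma$, and identify $\tG(F^+_{\bar v})$ with $\GL_4(F_v)$ for one place $v\mid\bar v$. By \cite[Theorem 3.1.2]{CN}, $r_\pi|_{\Gamma_{F_v}}$ is an extension of two crystalline representations of dimension two. Their Hodge--Tate weights are those of the two blocks of $\lambda$. The determinant of the subrepresentation, evaluated at $p$, is the $U_p$-eigenvalue. This eigenvalue reduces to $\psi(\Frob_v)^{\pm2}$, with a sign which depends only on the identification of $M$ with $\GL_2$. Since $\ell$ is prime to the orders of $\rb$ and $\omega$, the element $\varphi_v$ acts on the subrepresentation by the scalar $\psi(\varphi_v)^{\pm1}$. Conjugate self-duality gives the same sign at $v^c$. This proves (2).

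As $a$ is large, the slopes of the two crystalline pieces are far apart. By local-global compatibility, $\pi_{\bar v}$ is therefore irreducibly induced from an unramified representation $\pi_1\otimes\pi_2$ matching these pieces. Up to twist, $\pi_1\otimes\pi_2$ is the ordinary part of its Jacquet module. The image of the $\pi$-part of $\mathsf D$ lies in the image of $\mathrm{Ord}_P(V_\lambda^\vee\otimes\pi_\Sigma)$. For either factor $\GL_2(\Q_p)$, this is a sum of copies of a twist of $\Sym^n\otimes\pi_b$. If the image is non-zero, then $\pi_b$ is infinite-dimensional, since $n>0$. Now apply Proposition \ref{centre}(1).
\end{proof}

\subsection{Proof of Proposition \ref{cong}}\label{ss:proof}
\emph{Step 1: passing from $\PGL_2$ to $\GL_2$.} The compact group
\[
\Omega=F^\times\backslash\A_F^\times/C_F\,\mathrm U(1)^f\,\R_{>0}
\]
has as identity component a torus of dimension $f-1$ with fundamental group $U$. At levels containing $Z_0$, the projection $\mathrm{pr}\colon X^M\to Y$ is a principal $\Omega$-bundle. So $(\mathrm{pr},\det)\colon X^M\to Y\times\Omega$ is a covering with group $\Omega[2]$ onto a union of components. This union surjects onto $Y\times\Theta\times\mu_\ell$, because $\Theta\times\mu_\ell$ has odd order. As $p$ is odd, pullback along the covering is injective.

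The character $\kappa$ defines a translation-invariant class $[\kappa]\in H^1(\Omega,k)$ which is non-zero on every component. Since $1\leq j-i\leq f-1$, there is a translation-invariant $\eta\in H^{j-i-1}(\Omega,k)$ with $[\kappa]\cup\eta\neq0$. Identify $k[\Theta]$ with the functions on $\Theta$, and put
\[
y(x\otimes\phi)=\mathrm{pr}^*x\cup{\det}^*(\psi\phi\,\eta),\qquad \iota(\xi)=[\kappa]\cup y(\xi).
\]
By the K\"unneth formula,
\[
\iota\colon H^i(Y_{K^\Sigma},k)_\m\otimes k[\Theta]\longrightarrow\cB
\]
is injective. It is equivariant for the groups $\PGL_2(F_v)$, $v\mid\Sigma$, and it twists the Hecke action by $\psi\theta\circ\det$. The Satake transform therefore gives the formula in (3).

It also shows that $\Delta_q$ acts on the source of $\iota$ as $D_q$ times a unit. Indeed, ratios of Satake parameters within one block contribute $D_q$. Ratios between the two blocks have residual order divisible by $\ell$, so they differ from $q$.

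\emph{Step 2: lifting.} Let $\xi=x\otimes\phi$, where $x\in H_c^i(Y_{K^\Sigma},k)_\m$ lifts an element of $V$. Only finitely many $\xi$ are needed. Choose $W$ as in \S\ref{ss:classical} so that each $y(\xi)$ comes from $H^{j-1}_c(X^M_{K_M^\Sigma M_0},W/\varpi)$. Then choose $a$. The Bockstein of this class is an element
\[
\beta\in H^j_c(X^M_{K_M^\Sigma M_0},W\otimes\kappa\delta^{-a-1}).
\]
Now $\cO/\varpi^2=k[\varpi]/\varpi^2$. Modulo $\varpi^2$ we have $\delta^{-a-1}=1$ and $\kappa=1+\varpi[\kappa]$. So the image of $\beta$ in $\cB$ is $\pm\iota(\xi)$. Apply Lemma \ref{res} modulo each $\varpi^n$ and take an inverse limit of finite sets. We obtain $h\in\mathsf D$ whose reduction $\bar h\in\cH$ satisfies $\mathrm{res}(\bar h)=\Delta_q^C\iota(\xi)$.

\emph{Step 3: conclusion.} Let $\alpha$ be a polynomial over $\cO$ in the Hecke operators of $\tG$ and the $t_v(\sigma)$ which vanishes at all the eigensystems of Lemma \ref{classical}. Cuspidal cohomology is semisimple and $\Pi_a$ is torsion free. So $\alpha$ kills the image of $h$ in $\Pi_a$, and hence the image of $\bar h$ in $\mathcal I_a$. By \eqref{roof}, the image of $\cH$ in $\mathcal I_a$ maps equivariantly to $\cB/\cB[\Delta_q^C]$. Therefore $\alpha$ kills $\Delta_q^{2C}\iota(\xi)$. By Step 1 it kills $D_q^{2C}V\otimes k[\Theta]$.

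The image of the Hecke algebra in $\prod_\cS\overline\Z_p$ is finite over $\cO$, so it contains all traces by the Chebotarev density theorem. This proves (3). \qed

\section{Local-global compatibility}\label{s:lgc}

\subsection{The main result and first reductions}

\begin{thm}\label{lgc}
Let $\q$ be a prime of $\TT$ and let $v\mid p$. Then $\varrho_{\q,v}$ is a twist of the semisimplification of $\rho_\q|_{\Gamma_{F_v}}$ or of $\rho^c_\q|_{\Gamma_{F_v}}$.
\end{thm}

It suffices to prove, for all $\sigma,\sigma'\in\Gamma_{F_v}$, that the operator
\[
J=\bigl(t_v(\sigma)-\omega(\sigma)T(\sigma)^2\bigr)\bigl(t_v(\sigma')-\omega(\sigma')T(c\sigma'c)^2\bigr)
\]
is nilpotent on $\tH^*(K,k)_\m$. Indeed, modulo $\q$ one of the two factors then vanishes identically.

\begin{lem}\label{J1}
For every $Q$ and every test prime $q$ not below $Q$, the operator $(D_qJ)^C$ kills $\tH^*(K_1(Q),k)_\m$.
\end{lem}

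\begin{proof}
By Lemma \ref{boundary}, $J$ kills $\tH^*_\partial$. Let $V$ be a finite submodule of $\tH^i_!$; we may assume $i<3f$. Apply Proposition \ref{cong} with $\Theta=1$ and with $\Sigma$ containing the place below $v$. Let $I$ be the ideal of Theorem \ref{det} for $D_q^CV$. By Chebotarev, $\tr r$ maps to $T\psi+T^c\psi^{-1}\omega^{-2}$ modulo $I$. By \eqref{project}, $\tr r_v^+$ and $\tr r_v^-$ map to the two terms of this sum. So one of the factors of $J$ lies in $I$.
\end{proof}

\begin{lem}\label{J2}
There is an integer $n_0$ such that $(y_wJ)^{n_0}$ kills $\tH^*(K_1(Q),k)_\m$ for all $N$, all $Q$ and all $w\in Q$.
\end{lem}

\begin{proof}
Otherwise there are, for each $n$, a level $Q_n$, a place $w_n\in Q_n$ and a finite submodule $V_n$ with $(y_{w_n}J)^nV_n\neq0$. Let $\mathbf B$ be the ultraproduct of the rings $B_n$ of Theorem \ref{det}, and let $y=(y_{w_n})$. Then $yJ$ is not nilpotent, so it lies outside some prime $\mathfrak P$ of $\mathbf B$.

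The ultraproduct of the ideals $I$ is nilpotent. So the determinants give a representation $\rho$ of the ultrapower of $\Gamma_F$ over an algebraic closure of the residue field of $\mathfrak P$. Every non-zero element of $k[y]$ is a power of $y$ times a unit of $\mathbf B$. Hence $y$ is transcendental modulo $\mathfrak P$. The image of $\rho$ contains an element with eigenvalues $(1+y)^{\pm1}$.

Apply Lemma \ref{test} to the Galois conjugates of $\rho$ on the ultrapower of $\Gamma_{\tF}$, and then apply Chebotarev for each $n$. This gives test primes $q_n$ with $(D_{q_n})\notin\mathfrak P$, which contradicts Lemma \ref{J1}.
\end{proof}

\subsection{Proof of Theorem \ref{lgc}}
Let $s=3f+1$. For each $N$ choose a set $Q_N$ of $s$ places as in \S\ref{ss:gal}. A finite module $W$ over $S_\infty=k[[y_1,\dots,y_s]]$ is a representation of $K_0(Q_N)/K_1(Q_N)$ for large $N$. Let $\mathsf F^i(W)$ be obtained from the ultraproduct of the groups $\tH^i(K_0(Q_N),W)_\m$ by inverting $J$. Extend $\mathsf F^i$ to unions of finite modules by direct limits. This is a cohomological functor concentrated in degrees $[0,3f]$. By Lemma \ref{J2} and Hochschild--Serre, there is an $n_1$ such that each $y_b^{n_1}$ kills every $\mathsf F^i(W)$.

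Let $W_0$ be the injective hull of $k$ over $S_\infty$, and let $W_b\subset W_0$ be the common kernel of $y_1^{n_1},\dots,y_b^{n_1}$. We have exact sequences
\[
0\to W_{b+1}\to W_b\xrightarrow{\,y_{b+1}^{n_1}\,}W_b\to0 .
\]
The last map is zero on $\mathsf F^*$, so $\mathsf F^i(W_b)$ injects into $\mathsf F^{i+1}(W_{b+1})$. Thus $\mathsf F^i(W_0)$ injects into $\mathsf F^{i+s}(W_s)=0$. The module $k$ has a finite resolution by sums of copies of $W_0$, so $\mathsf F^*(k)=0$.

The index of $K_0(Q_N)$ in $K$ is $2^s$ modulo $p$. So $\tH^*(K,k)_\m$ injects into $\tH^*(K_0(Q_N),k)_\m$. It follows that $J$ is locally nilpotent on the ultrapower of $\tH^*(K,k)_\m$, and hence nilpotent on $\tH^*(K,k)_\m$. \qed

\begin{cor}\label{small}
Let $\q$ be a prime of $\TT$.
\begin{enumerate}
\item If $\rho_\q$ has finite image, then $\q$ is maximal.
\item If $\rho_\q$ is not dense, or if $\rho_\q^c$ is a twist of $\rho_\q$, then $\dim\TT/\q\leq2f$.
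\end{enumerate}
\end{cor}

\begin{proof}
(1) By the theorem, the traces of each $\varrho_{\q,v}$ are algebraic over $k$. So $\q$ lies above a closed point of $\Spec R$, and $\TT$ is finite over $R$.

(2) Suppose that $\rho_\q$ is not dense and has infinite image. Then it is $\chi\oplus\chi^{-1}\omega^{-1}$, or it is induced from a character $\chi$ of a quadratic extension of $F$. In the second case the product of $\chi$ with its conjugate has finite order. The character takes values in a local domain $A$ which is finite over $\TT/\q$. In both cases, class field theory shows that $\chi$ factors through an abelian group of $\Z_p$-rank at most $[F:\Q]=2f$. So there are $2f$ elements of $\m_A$ modulo which $\chi$ has finite order. By (1), $\dim A\leq2f$.

Suppose next that $\rho_\q^c$ is a twist of $\rho_\q$. Comparing determinants shows that the twist is quadratic. Choose one place $v$ above each $p$-adic place of $F^+$. Pull back the two elements of Lemma \ref{two} to $\TT/\q$ along the pseudocharacter of $\rho_\q\omega|_{\Gamma_{F_v}}$. This gives $2f$ elements. Let $\q'\supset\q$ be a prime which contains them. By the theorem, $\varrho_{\q',v}$ and $\varrho_{\q',v^c}$ are quadratic twists of the semisimplification of $\rho_{\q'}\omega|_{\Gamma_{F_v}}$. So they are smooth-bearing, and $\q'$ is maximal by Lemma \ref{dim}(2).
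\end{proof}

\section{Selmer groups}\label{s:selmer}

\subsection{The statement}
Let $\cA=k[[u]]$ and $L=k((u))$. Let $\rho\colon\Gamma_F\to\GL_2(\cA)$ be continuous and unramified outside $S$, with determinant $\omega^{-1}$ and semisimplified reduction $\rb$. Assume that $\rho$ is dense and that $\rho^c$ is not a twist of $\rho$. The Zariski closure of the image of $(\rho,\rho^c)$ in $\PGL_2^2$ is then the whole group or the graph of an inseparable isogeny. It is connected and perfect, and $\rho\otimes\rho^c$ is absolutely irreducible over $L$. In the second case this is Steinberg's tensor product theorem.

\begin{prop}\label{selmer}
Let $\Sigma$ be a set of $p$-adic places of $F^+$ with $j=4(f-|\Sigma|)\leq f$. Let $T=\rho\otimes\rho^c\otimes\omega^m\psi^{\pm2}$, with $m\in\Z$. There is an integer $B$ and, for most $N$, a set $\cP_N$ of at most $B$ rational primes and a character
\[
\theta_N\colon\Gamma_\Q\to(1+u\cA)/(1+u^N\cA),
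\]
unramified outside $\cP_N$, such that for all $n\leq N$ the kernel of
\[
H^1(\Gamma_{F,S\cup\cP_N},T\theta_N/u^n)\to\prod_{v\mid\Sigma}H^1(F_v,T\theta_N/u^n)
\]
is killed by $u^B$. The sets $\cP_N$ can be taken to avoid any given finite set.
\end{prop}

\subsection{Proof of Proposition \ref{selmer}}
\emph{Step 1: ranks.} Tensor induction gives two extensions $T_1,T_2$ of $T$ to $\Gamma_{F^+}$, which differ by the quadratic character of $F/F^+$. Number them so that every complex conjugation has invariants of rank $3$ on $T_1$ and of rank $1$ on $T_2$. The kernel in the proposition is the sum of the analogous groups $\Sel_n(T_1)$ and $\Sel_n(T_2)$ over $F^+$.

Call $(\cP_N,\theta_N)_N$ a \emph{system} if $|\cP_N|$ is bounded and the local cohomology of $T_b\theta_N/u^n$ above $\cP_N$ has length bounded independently of $N$ and $n$. The empty sets form a system. Below, $O(1)$ is a quantity which may depend on the given system, but not on $N$, $n$, or the parameter $M$ of Step 3.

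By the choice of $\psi$, the local $H^0$ and $H^2$ vanish at all places of $S$, and the global $H^0$ vanishes for $T_b/u$ and its dual. Hence $\Sel_n(T_b)=\Sel_N(T_b)[u^n]$. These modules have a bounded number of generators. Let $h_b$ be the number of elementary divisors of $\Sel_N(T_b)$ which are unbounded along the ultrafilter. For each $n$ and most $N$,
\[
\len\Sel_n(T_b)=h_bn+O(1).
\]
Define $h_b^*$ in the same way from the dual Selmer groups. Relaxing their conditions at $\cP_N$ changes them by bounded length, so the definition makes sense. The Greenberg--Wiles formula gives
\begin{equation}\label{gw}
h_1-h_1^*=j-3f<0,\qquad h_2-h_2^*=j-f\leq0 .
\end{equation}
We shall construct from any system a new one, with invariants $h_b'$, such that
\begin{equation}\label{drop}
h_b^*>0\quad\Longrightarrow\quad h_b'\leq\max(h_b-1,0)\qquad(b=1,2).
\end{equation}
This suffices. By \eqref{gw}, we always have $h_1^*>0$, and $h_2^*>0$ whenever $h_2>0$. So iteration first makes $h_1$ zero and keeps it zero, and then makes $h_2$ zero.

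\emph{Step 2: a Galois element.} Let $L_0$ be the compositum of $\tF$, $\Q(\zeta_p)$, the maximal abelian pro-$p$ extension of $\Q$, and the fields cut out by the conjugates of $\psi$. Choose $g\in\Gamma_{F^+}$ which is complex conjugation on $\tF$ and is trivial on the next two fields. We also require that $\psi(g)=1$ and that the other conjugates of $\psi$ are non-trivial on $g$. These conditions are compatible, because $p$ is unramified in $\tF$ and the conjugates of $\psi$ are independent.

On the tensor induction of $\rho$, the element $g$ has characteristic polynomial
\[
(X^2-1)(X^2-\tr\rho(g^2)X+1).
\]
The extension $L_0/F$ is solvable, so $\rho\otimes\rho^c$ remains absolutely irreducible with infinite image on $\Gamma_{L_0}$. By Burnside's theorem its trace takes infinitely many values on $g\Gamma_{L_0}$. So we may assume that $\tr\rho(g^2)\neq\pm2$.

Then $1$ is a simple eigenvalue of $g$ on each $T_b$. Let $\Phi(X)$ be the characteristic polynomial divided by $X-1$. We have $\Phi(1)\neq0$ and $\Phi(g)=e\otimes e^*$, for non-zero $g$-invariant vectors $e\in T_b$ and $e^*\in T_b^\vee$.

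\emph{Step 3: a new prime.} Fix a large integer $M$, and take $N\geq2M$. For each $b$ with $h_b>0$, choose a cocycle $x$ representing a class of order $u^M$ in $\Sel_M(T_b)$. For each $b$ with $h_b^*>0$, choose a cocycle $x^*$ representing a class of order at least $u^{M-O(1)}$ in the dual Selmer group modulo $u^M$. This is possible for most $N$.

Let $H\subset\Gamma_{L_0}$ be the subgroup which acts trivially on $T/u^N$. The quotient $\Gamma_{F^+}/H$ has a normal $\ell$-subgroup which acts on $T_b$ by a non-trivial character. So restriction to $H$ is injective on $H^1$, for $T_b\theta_N/u^M$ and for its dual. The $\cA$-span of $x(H)$ is Galois stable. By irreducibility it contains $u^{O(1)}T_b/u^M$, and similarly for $x^*$.

Hence there is $b_0=O(1)$ such that each of the conditions
\[
e^*(x(hg))\in u^{b_0}\cA,\qquad\langle e,x^*(hg)\rangle\in u^{b_0}\cA
\]
on $h\in H$ defines the empty set or a coset of a subgroup of index at least $p$. There are at most four conditions and $p>4$, so some $h$ violates them all.

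By Chebotarev, choose a new rational prime $l$ whose Frobenius is $hg$ in a sufficiently large finite Galois extension of $\Q$. Then $l\equiv1\bmod p^N$, and $l$ splits completely in $F^+$. One place $w\mid l$ has arithmetic Frobenius $hg$. At the other places above $l$ the character $\psi$ is non-trivial, so their local cohomology vanishes. Let $\chi\colon\Gamma_\Q\to\Z/p^N$ be surjective of conductor $l$, and put
\[
\cP'_N=\cP_N\cup\{l\},\qquad\theta_N'=\theta_N\cdot(1+u^M)^{\chi}.
\]
The local cohomology at $w$ is killed by $u^M$, so this is a system. Write $\Sel'_n$ for its Selmer groups.

\emph{Step 4: proof of \eqref{drop}.} Let $\tau$ generate tame inertia at $w$, with $\chi(\tau)=1$. Let $\sigma$ be an arithmetic Frobenius with $\chi(\sigma)=0$. On $T_b\theta_N'/u^N$ they act as $1+u^M$ and $g$. Let $z$ be a cocycle for a class in $\Sel'_{2M}(T_b)$. The relation $\sigma\tau=\tau^l\sigma$ gives
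\[
(g-1)z(\tau)=u^Mz(\sigma)\pmod{u^{2M}}.
\]
Apply $e^*$, and let $\bar z$ be the reduction of $z$ modulo $u^M$. We find
\[
e^*(\bar z(\sigma))=0,\qquad(g-1)\bar z(\tau)=0 .
\]
In particular $\Phi(1)\bar z(\tau)=e^*(\bar z(\tau))\,e$.

Modulo $u^M$ we have $\theta_N'=\theta_N$. Suppose that $h_b^*>0$. In the reciprocity law for $\bar z\cup x^*$, only the place $w$ can contribute. As $x^*$ is unramified there, this gives $\langle\bar z(\tau),x^*(\sigma)\rangle=0$. By the choice of $h$, it follows that $u^{b_1}\bar z(\tau)=0$ for some $b_1=O(1)$. So $u^{b_1}\bar z$ is unramified at $w$ and lies in the kernel of the map
\[
\Sel_M(T_b)\to\cA/u^M,\qquad x\mapsto e^*(x(\sigma)).
\]
For most $N$, the classes $u^{b_1}\bar z$ form a module of length at least $h_b'(M-b_1)$. If $h_b>0$, the displayed map has image of length at least $M-b_0$. Therefore
\[
h_b'(M-b_1)\leq\max(h_b-1,0)\,M+O(1).
\]
For $M$ large this is \eqref{drop}. \qed

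\section{Vanishing of completed cohomology}\label{s:van}

\subsection{The support in low degrees}

\begin{thm}\label{support}
Let $i<f'$, and let $\q$ be a prime of $\TT$ which contains the annihilator of $\tH^i(K,k)_\m$. Then $\rho_\q$ is not dense, or $\rho_\q^c$ is a twist of $\rho_\q$.
\end{thm}

\begin{proof}
Suppose not. Then $\mathrm{ad}^0\rho_\q$ and $\rho_\q\otimes\rho^c_\q$ are absolutely irreducible, and $\q$ is not maximal. Absolute irreducibility is an open condition, so it also holds at some prime $\p\supset\q$ of dimension one. By Corollary \ref{small}(1), $\rho_\p$ has infinite image, so it is dense. After enlarging $k$, we obtain a map $\TT\to\cA$ with kernel $\p$ and a representation $\rho$ as in Section \ref{s:selmer}.

\emph{Step 1: congruences.} The integer $j=4\lfloor i/4\rfloor+4$ is at most $f$. Choose $\Sigma$ as in Section \ref{s:cong}. By Lemma \ref{test} there is a test prime $q$ with $D_q\notin\p$. Since $\rho$ is irreducible, Lemma \ref{boundary} shows that $\p$ contains the annihilator of $D_q^C\tH^i_{!,\m}$. By compactness, for each $N$ there is a finite submodule $V_N\subset\tH^i_{!,\m}$ such that the annihilator of $D_q^CV_N$ maps to zero in $\cA/u^N$.

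For a character $\theta_N$ with values in $(1+u\cA)/(1+u^N\cA)$, put
\[
\rho_{1,N}=\rho\,\psi\theta_N,\qquad\rho_{2,N}=\rho^c(\psi\theta_N)^{-1}\omega^{-2}.
\]
We assume that the subrepresentation in Proposition \ref{cong}(2) is $r_v^+$. Otherwise interchange the indices $1,2$ and the signs in what follows. We have
\[
\Hom(\rho_{1,N},\rho_{2,N})=\rho\otimes\rho^c\otimes\omega^{-1}\psi^{-2}\theta_N^{-2}.
\]
Choose $\cP_N$ and $\theta_N$, avoiding $S$ and $q$, so that $\theta_N^{-2}$ is as in Proposition \ref{selmer}. Apply Proposition \ref{cong} to $V_N$ and $\theta_N$, with $Q=\emptyset$. We obtain sets $\cS_N$, reduced local rings $T_N=T_{\cS_N}$, and homomorphisms
\[
T_N\to\cA/u^N,\qquad\tr r\mapsto\tr\rho_{1,N}+\tr\rho_{2,N}.
\]

\emph{Step 2: Cayley--Hamilton algebras.} Let $R_N$ be the $T_N$-span of the image of $\Gamma_F$ in $\prod_{\cS_N}M_4(\overline\Q_p)$. It has a bounded number of generators as a $T_N$-module. To see this, let $\mathfrak r$ be the radical of $R_N\otimes_{T_N}k$. Its elements satisfy $x^4=0$, so $\mathfrak r^{15}=0$ by the Nagata--Higman theorem. The dimension of $\mathfrak r/\mathfrak r^2$ is controlled by the groups $\Ext^1$ over $\Gamma_{F,S\cup\cP_N}$ between the residual constituents. These are bounded because $|\cP_N|$ is.

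For $v$ above $\Sigma$, let $e_v\in R_N$ be the projector onto the $\psi(\varphi_v)$-eigenspace of $\varphi_v$. By Proposition \ref{cong}(2),
\begin{equation}\label{local}
(1-e_v)\,\sigma\,e_v=0\qquad(\sigma\in\Gamma_{F_v}).
\end{equation}
Let $e$ be one of the $e_v$. By Proposition \ref{cong}(1), $(1-e)R_Ne$ is non-zero at every $r\in\cS_N$. So it is a faithful $T_N$-module.

\emph{Step 3: a non-split extension.} Let $\mathbf T$, $\mathbf R$ and $\boldsymbol\Gamma$ be the ultraproducts of $T_N$, $R_N$ and $\Gamma_F$. Limits along the ultrafilter give a map $\mathbf T\to\cA$ and representations $\rho_1,\rho_2\colon\boldsymbol\Gamma\to\GL_2(\cA)$. Over $L$ these are absolutely irreducible and not isomorphic.

By Step 2, $\mathbf R_L=\mathbf R\otimes_{\mathbf T}L$ is a finite-dimensional Cayley--Hamilton quotient of $L[\boldsymbol\Gamma]$ with trace $\tr\rho_1+\tr\rho_2$. Its semisimple quotient is $\End(\rho_1)\times\End(\rho_2)$, in which $e=(1,0)$ \cite[\S1]{BC}. The $\mathbf T$-module $(1-e)\mathbf Re$ is finitely generated and faithful, so $(1-e)\mathbf R_Le\neq0$ by Nakayama's lemma. A second application of that lemma shows that this space is not contained in the square of the radical. So there is a non-split extension of $\mathbf R_L$-modules
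\[
0\to\rho_2\to X\to\rho_1\to0 .
\]

Since $\mathbf R$ is finite over $\mathbf T$, we can scale the cocycle $x$ of $X$ so that the standard lattice $X_0=\cA^4$ is stable under $\mathbf R$. Fix $n$. The ring $\mathbf R$ acts on $X_0/u^n$ through an ultraproduct of finite quotients of the $R_N$ of bounded order. So, for most $N$, the module $X_0/u^n$ comes from an $R_N$-module. This is an extension of $\rho_{1,N}/u^n$ by $\rho_{2,N}/u^n$, unramified outside $S\cup\cP_N$. By \eqref{local}, it splits at every place above $\Sigma$.

By Proposition \ref{selmer}, its class is killed by $u^B$. Thus $u^Bx$ is a coboundary modulo $u^n$ for every $n$. By compactness it is a coboundary, so $X$ splits. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $i<f'$. By Theorem \ref{support} and Corollary \ref{small}(2), the quotient of $\TT$ which acts faithfully on $\tH^i(K,k)_\m$ has dimension at most $2f$. By Lemma \ref{dim}(1), with $n=2f$, the dual of this module has dimension at most $4f$. This holds for every $\m$. The $p$-adic group has dimension $6f$, so $\tH_i(K,\F_p)$ has codimension at least $2f$. By Lemma \ref{boundary} the same holds for $\tH_i^{\mathrm{BM}}$. As noted in \S\ref{ss:aux}, the bound passes to every tame level. It passes to $\Z_p$-coefficients because $\tH_i(\Z_p)/p$ embeds in $\tH_i(\F_p)$. This proves (1).

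Let $\Lambda$ be the mod $p$ Iwasawa algebra of a small compact open subgroup. Poincar\'e duality gives a spectral sequence \cite[\S1.3]{CE}
\begin{equation}\label{pd}
\Ext^a_\Lambda\bigl(\tH^{\mathrm{BM}}_b(K^p,\F_p),\Lambda\bigr)\Longrightarrow\tH_{3f-a-b}(K^p,\F_p),
\end{equation}
and another with $\tH$ and $\tH^{\mathrm{BM}}$ interchanged. By (1), a non-zero term has $b\geq f'$ or $a\geq2f$. So $a+b\geq f'$. This proves (2) for $r=1$, and the general case follows by d\'evissage.

Finally, let $4\mid f$. For $1\leq i<q_0$ we have $2f>q_0+l_0-i$. The module $\tH_0$ is finite over $\Z_p$, so it has codimension $6f>q_0+l_0$. This gives Conjecture \ref{conj}(1). \qed

\begin{proof}[Proof of Corollary \ref{leopoldt}]
Modulo its nilradical, the Hecke algebra at $\m$ is a quotient of a Noetherian pseudodeformation ring. Choose a system of at most $3f$ parameters for it. By Corollary \ref{small}(1), every prime of $\TT$ which contains them is maximal. So $\dim\TT\leq3f$. By Lemmas \ref{dim}(1) and \ref{boundary}, every $\tH^{\mathrm{BM}}_b(K^p,\F_p)$ then has codimension at least $f$.

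A non-zero term of \eqref{pd} now has $b<f$ and $a\geq2f$, or $b\geq f$ and $a\geq f$. Hence $\tH_i(K^p,\F_p)=0$ for $i>f$. The assertions follow from the Bockstein sequence and Nakayama's lemma.
\end{proof}

\end{document}
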